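\documentclass[reqno]{amsart}

\usepackage{amsmath,amssymb,mathtools}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}{Assumption}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\dd}{\,\mathrm d}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cR}{\mathcal R}
\newcommand{\cU}{\mathcal U}
\newcommand{\sF}{\mathsf F}
\newcommand{\sG}{\mathsf G}
\newcommand{\sQ}{\mathsf Q}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\one}{\mathbf 1}
\newcommand{\norm}[1]{\lVert #1\rVert}
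\newcommand{\av}[1]{\langle #1\rangle}

\begin{document}

\title[Dynamical Friction in a Coulomb Plasma]
{Dynamical Friction and Brownian Motion in a Deterministic Coulomb Plasma
at All Positive Temperatures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We derive the Langevin equation for a heavy point charge from Newton's
equations for a three-dimensional plasma of \(N\) point charges.  All
particles interact through the exact Coulomb force, there is no cutoff and
no noise, and the temperature is arbitrary.  If the plasma starts in thermal
equilibrium and the charge number \(Z\) of the heavy particle satisfies
\(N^{3/4+\kappa}\le Z\ll N\), then its rescaled velocity converges, on its
own relaxation time scale, to an Ornstein--Uhlenbeck process.  The friction
coefficient is the one predicted by Chandrasekhar and Spitzer, including the
Coulomb logarithm \(\log(N/Z)\).  For smaller masses, the position converges
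to a Brownian motion with Einstein's diffusion constant.  The proof combines
an all-temperature partition-function estimate around the Debye cloud with an
explicit corrector built from Rutherford scattering.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A heavy charge immersed in a plasma is slowed down and shaken by the
surrounding particles.  Since the work of Landau \cite{Landau} and
Chandrasekhar \cite{Chandrasekhar}, both effects have been computed by summing
independent two-body collisions.  For the Coulomb force this sum diverges
logarithmically, and it is truncated by hand.  Consider a plasma of particles
with charge \(e\), mass \(m_0\), number density \(n_0\), and inverse
temperature \(\beta\).  For a slow heavy particle with charge \(Ze\) and
velocity \(V\), the computation predicts the \emph{dynamical friction} force
\begin{equation}\label{eq:law}
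 -\frac{4\sqrt{2\pi}}3\,n_0Z^2e^4m_0^{1/2}\beta^{3/2}(\log\Lambda)\,V,
\end{equation}
accompanied by a white noise; see \cite{Spitzer}.  Here \(\Lambda\) is the
ratio of the Debye length to the distance of closest approach
\(\beta Ze^2\).  The purpose of this article is to deduce \eqref{eq:law}, and
the corresponding Langevin equation, from the equations of motion.

We work on \(\T=\R^3/\Z^3\), with the periodic Coulomb potential
\[
 -\Delta g=4\pi(\delta_0-1),\qquad \int_\T g=0.
\]
The constant in the equation represents a neutralizing background.  The plasma
consists of \(N\) particles \((x_j,v_j)\) with \(m_0=1\) and
\(e^2=1/(N-1)\).  The heavy particle, called the tracer, has position \(X\),
velocity \(V\), mass \(M\), and charge number \(Z=(N-1)\eps\).  The
Hamiltonian is
\[
 \mathcal H_N=\frac M2|V|^2+\frac12\sum_{j}|v_j|^2
 +\frac1{N-1}\sum_{i<j}g(x_i-x_j)+\eps\sum_jg(x_j-X),
\]
and Newton's equations read
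\begin{equation}\label{eq:newton}
 \begin{aligned}
 \dot X&=V,& M\dot V&=\eps\sum_j\nabla g(x_j-X),\\
 \dot x_j&=v_j,& \dot v_j&=-\eps\nabla g(x_j-X)
   -\frac1{N-1}\sum_{i\ne j}\nabla g(x_j-x_i).
 \end{aligned}
\end{equation}
Since \(g\) is repulsive and bounded below, conservation of energy excludes
collisions.  The flow is therefore global for distinct initial positions, and
it preserves the Gibbs measure
\(\sG_N\propto e^{-\beta\mathcal H_N}\).

In these units the plasma period is of order one, and the Debye length is
\((4\pi\beta)^{-1/2}\).  A large value of \(\beta\) thus describes a box that
is many Debye lengths wide.  The distance of closest approach to the tracer is
\(\beta\eps\), so \(\log\Lambda\sim\log(1/\eps)\).  Set
\begin{equation}\label{eq:constants}
 \ell:=\log\frac1\eps,\qquad M_*:=N\eps^2\ell,\qquad
 \zeta:=\frac{4\sqrt{2\pi}}3\beta^{3/2}.
\end{equation}
To leading order, the force \eqref{eq:law} equals \(-\zeta M_*V\).

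The question is whether this force emerges from \eqref{eq:newton}.  The
picture of isolated collisions does not apply directly.  All scales between
\(\eps\) and \(1\) contribute equally to the logarithm, and each particle
feels all the others at all times.  Moreover, the force between plasma
particles is not square integrable.  For general initial data, even the
mean-field limit of this plasma is an open problem \cite{NamNguyen}.  We
answer the question for highly charged tracers, such as dust grains.

\begin{assumption}\label{ass}
The parameters \(\beta>0\) and \(0<\kappa<1/4\) are fixed, and
\(\eps=\eps_N\) satisfies
\[
 \eps\to0,\qquad \eps\ge N^{-1/4+\kappa}.
\]
\end{assumption}

\subsection{The Ornstein--Uhlenbeck limit}

When \(M\) is comparable to \(M_*\), the predicted relaxation time is of order
one.  Let \(P_N(t):=\sqrt M\,V(t)\).  Under \(\sG_N\), the vector \(P_N(0)\) is
independent of all other coordinates and has the Maxwellian density
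\[
 \mu(v):=(\beta/2\pi)^{3/2}e^{-\beta|v|^2/2}.
\]

\begin{theorem}\label{thm:OU}
Under Assumption~\ref{ass}, suppose that \(M_*/M\to\lambda\in(0,\infty)\), and
set \(\gamma=\lambda\zeta\).  Let \(f_0\) be a probability density on
\(\R^3\).  Distribute the initial data of \eqref{eq:newton} according to
\(\sG_N\), with the law of \(P_N(0)\) replaced by \(f_0\).  Then, for every
\(T>0\), the process \(P_N\) converges in law in \(C([0,T];\R^3)\) to the
solution of
\begin{equation}\label{eq:OU}
 \dd P=-\gamma P\dd t+\sqrt{2\gamma/\beta}\dd W,\qquad P(0)\sim f_0,
\end{equation}
where \(W\) is a standard Brownian motion independent of \(P(0)\).  In
particular, under \(\sG_N\),
\[
 \E[P_N(t)\otimes P_N(0)]\longrightarrow\beta^{-1}e^{-\gamma t}\,\Id,
 \qquad t\ge0.
\]
\end{theorem}

The theorem covers the whole relaxation of the tracer to thermal equilibrium.
To our knowledge, it is the first derivation of \eqref{eq:law}, or of any
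Langevin equation, from a deterministic particle system with Coulomb
interactions.

\subsection{Brownian motion and Einstein's relation}

For a lighter tracer, a unit time interval contains many relaxation times, and
the natural observable is the displacement
\[
 Y_N(t):=\sqrt{M_*}\int_0^tV(s)\dd s.
\]

\begin{theorem}\label{thm:BM}
Under Assumption~\ref{ass}, suppose that \(M\ge\eps^{-2}\) and
\(M/M_*\to0\).  Then, under \(\sG_N\), the finite-dimensional distributions of
\(Y_N\) converge to those of \(\sqrt{2/(\beta\zeta)}\,W\).
\end{theorem}

Thus the diffusion constant of the tracer is asymptotic to
\((\beta\zeta M_*)^{-1}\).  This is Einstein's relation for the friction
\eqref{eq:law}.

\begin{remark}
The results have three limitations.  The plasma starts at or near
equilibrium (see Remark~\ref{rem:iid}), and all interactions are repulsive.
The tracer is slow, so only the linear part of Chandrasekhar's
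velocity-dependent law appears.  Finally, the charge must exceed \(N^{3/4}\).
In particular, we do not derive the Landau equation for identical particles.
The exponent \(3/4\) has a heuristic meaning.  The tracer moves a distance
about \(M_*^{-1/2}\) in unit time, and this is smaller than \(\eps\) when
\(N\eps^4\gg1\).  For smaller charges, its closest collisions should depend
sensitively on its past motion.  We do not claim that the conclusions fail
there.
\end{remark}

The proofs have a static part and a dynamical part.  The static part rests on
the idea of Wang and Zhao \cite{WZ}.  They split the Coulomb kernel into a
positive-definite coarse part and a remainder that is small in \(L^1\), and
thereby bound the centered partition function uniformly in \(N\) at every
temperature.  We apply this around the nonlinear Debye cloud of the tracer.
It shows that \(\sG_N\) has a density bounded in every \(L^p\), \(p<\infty\),
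with respect to a product measure.  Since \(\sG_N\) is invariant, estimates
for independent particles then hold at all times.  The force between plasma
particles has moments only below order \(3/2\), so we need the partition
function beyond \(3\beta\), for arbitrary \(\beta\).

For the dynamical part, we attach to each plasma particle the momentum that it
has yet to receive from the tracer in a two-body collision.  This quantity has
a closed form, given in \eqref{eq:k}.  Summed over the particles, it is a
corrector for the momentum of the tracer.  Its initial value produces the
noise, and its response to the motion of the tracer produces the friction.
The collective effects of the plasma, including dynamical screening, are
smaller by a factor \(\ell^{-1/2}\).

\subsection{Related works}

Mechanical derivations of the Ornstein--Uhlenbeck process go back to Holley
\cite{Holley} and to D\"urr, Goldstein, and Lebowitz \cite{DGL}; see Kusuoka
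and Liang \cite{KusuokaLiang} for short-range potentials.  In these works the
bath is an ideal gas.  Ford, Kac, and Mazur \cite{FKM} treated harmonic baths.
For interacting hard spheres at low density, Bodineau, Gallagher, and
Saint-Raymond derived Brownian motion \cite{BGS1} and the Ornstein--Uhlenbeck
process \cite{BGS2}.  Their arguments use the finite range of the interaction.

For mean-field baths, Duerinckx and Saint-Raymond \cite{DSR} obtained the
Lenard--Balescu correction for a tagged particle.  Their potential is smooth,
and their times are much shorter than the relaxation time.  Nota, Simonella,
and Vel\'azquez \cite{NSV} analyzed the Coulomb logarithm for fixed scatterers
and obtained the kinetic equation formally.  H\"ofer and Winter
\cite{HoferWinter} computed the stopping force on a fast point charge,
starting from a screened Vlasov--Poisson equation instead of particles.

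Recent results on singular forces concern the collisionless limit.  They cover
planar Coulomb particles \cite{DJ2d}, sub-Coulomb forces in three dimensions
\cite{NamNguyen}, and three-dimensional Coulomb particles with noise
\cite{FengWang}.  Closest to our setting, Duerinckx and Jabin \cite{DJeq}
study fluctuations around the Gibbs state and obtain the linearized Vlasov
equation.  Here the tracer perturbs the plasma nonlinearly at scale \(\eps\),
and the limit is dissipative.

Partition-function estimates similar to those of \cite{WZ} were obtained
independently by Delgadino, Gvalani, and Rosenzweig \cite{DGR}.  The Mayer
expansion in \cite{WZ} builds on work of Duerinckx and Jabin, as explained
there.  Three other ingredients have precedents.  Gibbs invariance was used to
control singular forces in \cite{BHJ}.  Correctors are classical in diffusion
approximation \cite{PSV}.  The asymptotic Kepler velocity serves as a
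coordinate for the Vlasov--Poisson system with a point charge in \cite{PWY}.

\subsection{Outline of the article}

Section~\ref{sec:prelim} fixes the notation and constructs the Debye cloud.
Section~\ref{sec:static} contains the partition-function and commutator
estimates.  In Section~\ref{sec:corrector} we build the corrector and extract
the Coulomb logarithm.  Section~\ref{sec:langevin} derives the Langevin
equation and proves Theorem~\ref{thm:BM}.  Section~\ref{sec:tight} proves
tightness and Theorem~\ref{thm:OU}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}

Assumption~\ref{ass} is in force throughout, \(T>0\) is fixed, and \(N\) is
large.  Constants \(C\) may depend on \(\beta\), \(\kappa\), \(T\), and the
fixed cutoff functions, but never on \(N\).  We write \(\E\) for expectation
under \(\sG_N\), and \(\mu(u)\) for the value of \(\mu\) at speed \(u\).

Functions on \(\T\) are identified with periodic functions on \(\R^3\).  With
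\(d(y):=\operatorname{dist}(y,\Z^3)\), we have \(|g-d^{-1}|\le C\) and
\(|\nabla g|\le Cd^{-2}\).  The function \(g(y)-|y|^{-1}\) is smooth near the
origin.

We use the relative coordinates \(y_j=x_j-X\) and \(z_j=(y_j,v_j)\), and set
\[
 S(f):=\sum_{j=1}^Nf(z_j).
\]
We write \(S_t(f)\) when the configuration is taken at time \(t\).  Thus
\(M\dot V=S(\eps\nabla g)\).

A scalar function is \emph{symmetric} if it is invariant under all signed
permutation matrices \(O\).  A vector field \(h(y,v)\) is \emph{equivariant}
if \(h(Oy,Ov)=Oh(y,v)\) for all such \(O\).  Under a symmetric measure,
equivariant fields \(h,h'\) have mean zero, and the means of \(h\otimes h'\)
and \(\nabla_yh\) are multiples of the identity.

\subsection{The Debye cloud}

\begin{lemma}\label{lem:cloud}
There is a symmetric probability density \(\rho\) on \(\T\) such that
\[
 \rho=ce^{-\beta\Phi},\qquad \Phi:=\eps g+g*\rho,
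\]
for a constant \(c>0\), and
\begin{equation}\label{eq:cloud}
 \rho\le Ce^{-\beta\eps/d},\qquad |\rho-1|\le C\eps d^{-1},\qquad
 |\nabla g*\rho|\le C\eps d^{-1/4}.
\end{equation}
\end{lemma}

\begin{proof}
For a probability density \(\varrho\), let \(\mathcal T\varrho\) be the
probability density proportional to \(\exp(-\beta\eps g-\beta g*\varrho)\).
The exponent has mean zero, so the integral of this exponential is at least
one by Jensen's inequality.  Since \(g\ge d^{-1}-C\), we get
\(\mathcal T\varrho\le C_0e^{-\beta\eps/d}\).  The symmetric probability
densities bounded by \(C_0\) form a closed convex subset of \(L^2(\T)\).  The
map \(\mathcal T\) is continuous and compact on this set, because convolution
with \(g\in L^2\) is compact from \(L^2\) to \(C(\T)\).  Schauder's theorem
gives a fixed point \(\rho\).  It satisfies \(c\le1\) and the first bound in
\eqref{eq:cloud}.

Since \(\rho\le C_0\) and the Fourier coefficients of \(g\) are nonnegative,
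\[
 \frac1C\int(\rho-1)^2\le\int(\rho-1)\log\rho
 =-\beta\int(\rho-1)\Phi
 \le\beta\eps\norm g_{L^2}\norm{\rho-1}_{L^2}.
\]
Hence \(\norm{\rho-1}_{L^2}\le C\eps\), and
\(|g*\rho|=|g*(\rho-1)|\le C\eps\).  It follows that
\(|e^{-\beta\Phi}-1|\le C\eps/d\).  Integrating, we get \(|c-1|\le C\eps\),
and the second bound follows.  Finally,
\(|\nabla g*(\rho-1)|\le C\eps\,d^{-2}*d^{-1}\le C\eps\log(2/d)\).
\end{proof}

Let \(m:=\rho(y)\mu(v)\dd y\dd v\), and let \(\norm\cdot_p\) be the norm of
\(L^p(\T\times\R^3,m)\).  Let \(\sQ_N\) be the product law under which \(X\) is
uniform, \(\sqrt M\,V\) has density \(\mu\), and each \(z_j\) has law \(m\).  We
write \(\E_0\) for its expectation.

\section{Uniform partition-function and commutator estimates}
\label{sec:static}

\subsection{The partition function}

For an even function \(K\) on \(\T\), set
\begin{gather*}
 K^\circ(y,y'):=K(y-y')-K*\rho(y)-K*\rho(y')+\int(K*\rho)\rho,\\
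 \cU(K):=\frac1{N-1}\sum_{i<j}K^\circ(y_i,y_j).
\end{gather*}
The potential energy in \(\mathcal H_N\) equals \(\cU(g)+\sum_j\Phi(y_j)\) up
to a constant.  Therefore
\begin{equation}\label{eq:density}
 \frac{\dd\sG_N}{\dd\sQ_N}=\frac{e^{-\beta\cU(g)}}{\E_0e^{-\beta\cU(g)}}.
\end{equation}
We use the following result.

\begin{theorem}[{Wang--Zhao \cite[Theorem~3.1]{WZ}}]\label{thm:WZ}
There are universal constants \(c,C>0\) with the following property.  Let
\(\xi_1,\ldots,\xi_N\), \(N\ge2\), be independent with common law \(\varrho\).
Let \(K\in L^2(\varrho^{\otimes2})\) have mean zero in each variable.  If
\(b>0\) and \(b\norm{K_-}_{L^\infty}\le c\), then
\[
 \E\exp\Bigl(-\frac b{N-1}\sum_{i<j}K(\xi_i,\xi_j)\Bigr)
 \le\exp\bigl(Cb^2\norm K_{L^2(\varrho^{\otimes2})}^2\bigr).
\]
\end{theorem}

The next proof is the heat-kernel argument of \cite{WZ}, adapted to the torus.

\begin{proposition}\label{prop:partition}
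For every \(b>0\), we have \(1\le\E_0e^{-b\,\cU(g)}\le C_b\).  Consequently,
for \(1\le p_1<p_2<\infty\) and every random variable \(F\),
\begin{equation}\label{eq:transfer}
 \norm F_{L^{p_1}(\sG_N)}\le C\norm F_{L^{p_2}(\sQ_N)}.
\end{equation}
In particular, if \(\int f\dd m=0\), then
\begin{equation}\label{eq:linear}
 \E|S(f)|\le C\sqrt N\norm f_2,\qquad
 \norm{S(f)}_{L^3(\sG_N)}\le C\bigl(\sqrt N\norm f_2+N^{1/4}\norm f_4\bigr),
\end{equation}
with a constant depending only on \(\beta\).
\end{proposition}

\begin{proof}
The lower bound is Jensen's inequality.  Let \(p_t\) be the periodic heat
kernel, and write \(g=g^{\rm c}+g^{\rm s}\) with
\(g^{\rm s}=4\pi\int_0^\tau p_t\dd t\) and \(\tau\le1\).

The coarse part \(g^{\rm c}\) is smooth, and its Fourier coefficients at
nonzero frequencies are positive.  Hence \((g^{\rm c})^\circ\) is positive
semidefinite and bounded by \(4\norm{g^{\rm c}}_{L^\infty}\).  Adding and
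subtracting the diagonal terms gives
\(\cU(g^{\rm c})\ge-4\norm{g^{\rm c}}_{L^\infty}\).

The remainder is nonnegative, has integral \(4\pi\tau\), and is bounded in
\(L^2(\T)\).  Thus \((g^{\rm s})^\circ\ge-8\pi\tau\norm\rho_{L^\infty}\).  By
\eqref{eq:cloud}, we can choose \(\tau\), depending only on \(b\) and
\(\beta\), so that Theorem~\ref{thm:WZ} applies to \((g^{\rm s})^\circ\).  This
proves the upper bound.

Taking \(b=p\beta\) shows that the density \eqref{eq:density} is bounded in
\(L^p(\sQ_N)\) for every \(p<\infty\).  H\"older's inequality gives
\eqref{eq:transfer}.  Expanding the second and fourth moments of \(S(f)\) under
\(\sQ_N\) then gives \eqref{eq:linear}.
\end{proof}

\subsection{The commutator}

By \eqref{eq:newton}, we have \(\dot v_j=-\nabla\Phi(y_j)+E_j\), where
\[
 E_j:=-\frac1{N-1}\sum_{i\ne j}
 \bigl(\nabla g(y_j-y_i)-\nabla g*\rho(y_j)\bigr).
\]
The effect of this fluctuating field on an observable \(S(h)\) is
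\[
 \cC(h):=\sum_jE_j\cdot\nabla_vh(z_j).
\]

\begin{lemma}\label{lem:commutator}
Suppose that, for almost every \(y\), the function \(h(y,\cdot)\) is \(C^1\)
and grows at most polynomially, together with its gradient.  For
\(1<p<3/2\),
\[
 \E|\cC(h)|\le C\sqrt N\,
 \Bigl\lVert\int|v||h|\mu\dd v\Bigr\rVert_{L^2(\T)}
 +C_pN^{2/p-1}\norm{\nabla_vh}_p.
\]
\end{lemma}

\begin{proof}
We may assume that \(h\) is scalar and that the right-hand side is finite.  Set
\[
 \phi(z,z'):=-\bigl(\nabla g(y-y')-\nabla g*\rho(y)\bigr)\cdot\nabla_vh(z),
 \qquad \bar\phi(z'):=\int\phi(z,z')\,m(\mathrm dz).
\]
The kernel \(\phi\) has mean zero in \(z'\).  Hence \(\bar\phi\) has mean zero,
and \(\phi^\circ:=\phi-\bar\phi(z')\) has mean zero in each variable.  We have
\[
 \cC(h)=S(\bar\phi)+\frac1{N-1}\sum_{i\ne j}\phi^\circ(z_j,z_i).
\]

Let \(J:=\rho\int\nabla_vh\,\mu\dd v=\beta\rho\int vh\,\mu\dd v\).  Then
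\(\bar\phi\) is the centering of the function
\(y'\mapsto-\int\nabla g(y-y')\cdot J(y)\dd y\).  Since \(\nabla g\in L^1\) and
\(\rho\) is bounded, \(\norm{\bar\phi}_2\le C\norm J_{L^2(\T)}\).  By
\eqref{eq:linear}, this gives the first term.

For the double sum, recall the von Bahr--Esseen inequality \cite{vBE}:
martingale differences \(D_j\) satisfy
\(\E|\sum D_j|^p\le2\sum\E|D_j|^p\) for \(1\le p\le2\).  Apply it to the terms
with \(i<j\), first in \(j\) and then, conditionally on \(z_j\), in \(i\).
Treat the terms with \(i>j\) in the same way.  We obtain
\[
 \E_0\Bigl|\sum_{i\ne j}\phi^\circ(z_j,z_i)\Bigr|^p
 \le CN^2\norm\phi_{L^p(m\otimes m)}^p
 \le CN^2\norm{\nabla g}_{L^p(\T)}^p\norm{\nabla_vh}_p^p.
\]
Here \(\nabla g\in L^p\) because \(p<3/2\).  Inequality \eqref{eq:transfer}
completes the proof.
\end{proof}

\section{The scattering corrector and the Coulomb logarithm}
\label{sec:corrector}

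\subsection{Rutherford scattering}

For \(y\in\R^3\setminus\{0\}\) and \(v\in\R^3\), write
\[
 r=|y|,\quad n=y/r,\quad u=|v|,\quad w=(u^2+2\eps/r)^{1/2},\quad a=v+wn.
\]
Since \(w>u\), the vector \(a\) does not vanish.  Define
\begin{equation}\label{eq:k}
 k:=\frac{2\eps}r\frac a{|a|^2},\qquad q:=\frac\eps{r|a|^2},\qquad
 \cA_0:=v\cdot\nabla_y+\frac{\eps n}{r^2}\cdot\nabla_v.
\end{equation}
The operator \(\cA_0\) generates the motion in the potential \(\eps/r\), and
\(v+k\) is the outgoing asymptotic velocity.  We only need the following
explicit facts.  In them, \(\av\cdot\) denotes the average over the direction
of \(v\), with \(y\) and \(u\) fixed.

\begin{lemma}\label{lem:kepler}
We have \(\cA_0w=0\) and \(\cA_0k=-\eps n/r^2\).  Moreover,
\begin{gather}
 |k|\le2w,\qquad |k|\le4qw,\qquad |\nabla_vk|\le Cq,\qquad
 |\nabla_yk|\le Cqw/r,\label{eq:k-point}\\
 k\cdot n=\frac\eps{rw}(1+2q),\qquad
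 \Bigl|1+\frac{n\cdot v}w\Bigr||k|\le\frac{4\eps}{rw}.\label{eq:k-radial}
\end{gather}
With \(L:=\log\bigl(r(w+u)^2/(2\eps)\bigr)\) and \(1<p\le3/2\),
\begin{gather}
 \av{|k|}=\frac{2\eps}{rw},\qquad
 \av{|k|^2}=\frac{2\eps^2L}{r^2uw},\qquad
 \av{|k|^4}=\frac{4\eps^2}{r^2},\label{eq:k-av}\\
 \av{q^2}=\frac14,\qquad
 \av{q^p}\le C_p(\eps/r)^{2-p}u^{2p-4}.\label{eq:q-av}
\end{gather}
\end{lemma}

\begin{proof}
The identity \(\cA_0w=0\) is conservation of energy.  Expanding \(|a|^2\) gives
\begin{equation}\label{eq:a}
 w(w+n\cdot v)=\tfrac12|a|^2+\eps/r.
\end{equation}
Since \(\cA_0r=n\cdot v\) and \(\cA_0n=(v-(n\cdot v)n)/r\), we obtain
\[
 \cA_0a=\frac wra-\frac{|a|^2}{2r}n,\qquad \cA_0(r|a|^2)=w|a|^2.
\]
The quotient rule now gives \(\cA_0k=-\eps n/r^2\).

From \((w-u)(w+u)=2\eps/r\), we get \(\eps/(rw)\le w-u\le|a|\le2w\).  Together
with \(|\nabla_va|\le C\) and \(|\nabla_ya|\le Cw/r\), this proves
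\eqref{eq:k-point}.  Both claims in \eqref{eq:k-radial} follow from
\eqref{eq:a}, using \(|a|\le2w\) and \(|k|\le2w\) for the second.

When the direction of \(v\) is uniform, \(|a|^2\) is uniform on the interval
\([(w-u)^2,(w+u)^2]\), which has length \(4uw\).  Hence
\[
 \av{|a|^{-1}}=\frac1w,\quad \av{|a|^{-2}}=\frac L{2uw},\quad
 \av{|a|^{-4}}=\frac{r^2}{4\eps^2},\quad
 \av{|a|^{-2p}}\le\frac{C_p}{uw}\Bigl(\frac{rw}\eps\Bigr)^{2p-2}.
\]
These formulas give \eqref{eq:k-av} and \eqref{eq:q-av}, since
\(w^{2p-3}\le u^{2p-3}\).
\end{proof}

We have \(0\le L\le\log(4+2ru^2/\eps)\).  Thus, for \(r\) in a bounded set,
\begin{equation}\label{eq:dominate}
 \av{|k|^2}\le C\eps^2\ell\,\frac{1+u}{r^2u^2},
 \qquad L/\ell\to1\quad\text{for fixed }r,u>0.
\end{equation}

\subsection{Periodization}

For a function \(F\) on \(\R^3\times\R^3\) with bounded support in \(y\), set
\[
 \Pi F(y,v):=\sum_{\nu\in\Z^3}F(y+\nu,v).
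\]
The sum has a bounded number of nonzero terms, so
\(\norm{\Pi F}_p^p\le C\int_{\R^6}|F|^p\rho\mu\).

Fix a compact set \(\Omega\subset\R^3\) that contains no nonzero lattice point.
By \eqref{eq:cloud}, the screened force differs little from the two-body force
on this set:
\begin{equation}\label{eq:F}
 \sF:=-\nabla\Phi-\eps n/r^2\quad\text{satisfies}\quad
 |\sF|\le C\eps r^{-1/4}\quad\text{on }\Omega.
\end{equation}

\begin{definition}\label{def:adm}
Let \(0<R\le\max_\Omega r\).  A vector field \(H(y,v)\) is \emph{admissible
with radius \(R\)} if it is smooth for \(y\ne0\), is equivariant, vanishes
unless \(y\in\Omega\) and \(r\le R\), and satisfies
\[
 |H|\le A|k|,\qquad |\nabla_vH|\le Aq,\qquad |\nabla_yH|\le Aqw/r.
\]
Constants below may depend on \(\Omega\) and \(A\), but not on \(R\).
\end{definition}

For admissible \(H\), we write \(h=\Pi H\) and define the friction coefficient
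\begin{equation}\label{eq:zetaN}
 \zeta_N[H]:=\frac\beta{3\eps^2\ell}\int_{\R^6}
 H\cdot\Bigl(\frac{\eps n}{r^2}+\sF\Bigr)\rho\mu\dd y\dd v.
\end{equation}

\begin{lemma}\label{lem:norms}
Let \(H\) be admissible with radius \(R\), and let
\(k_R:=\Pi(|k|\one_{r\le R})\), so that \(|h|\le Ak_R\).  For \(1<p<3/2\),
\begin{gather}
 \norm{(1+u)k_R}_2^2\le C\eps^2\ell R,\qquad
 \norm{(1+u)k_R}_4^4\le C\eps^2R,\label{eq:n1}\\
 \Bigl\lVert\int(1+u)k_R\,\mu\dd v\Bigr\rVert_{L^2(\T)}
 +\norm{\Pi(\sF\cdot\nabla_vH)}_2\le C\eps\sqrt R,\label{eq:n2}\\
 \norm{\nabla_yh}_2\le C\sqrt R,\qquad
 \norm{\nabla_vh}_p\le C\eps^{2/p-1}\sqrt R.\label{eq:n3}
\end{gather}
Moreover, \(|\zeta_N[H]|\le C\) and
\begin{equation}\label{eq:mean}
 \int\nabla_yh\dd m=-\eps^2\ell\,\zeta_N[H]\,\Id.
\end{equation}
\end{lemma}

\begin{proof}
We first average over the direction of \(v\).  We then use
\(\int_{r\le R}r^{-2}\dd y=4\pi R\) and the integrability of \(u^{-s}\mu\) for
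\(s<3\).  In this way \eqref{eq:n1} follows from \eqref{eq:k-av} and
\eqref{eq:dominate}.  Estimate \eqref{eq:n2} follows from
\(\av{|k|}\le2\eps/(ru)\), \(\av{q^2}=1/4\), and \eqref{eq:F}.  For the first
bound in \eqref{eq:n3}, note that \(\rho\le Ce^{-\beta\eps/r}\) gives
\(\rho w^2\le C(1+u^2)\).  The second follows from \eqref{eq:q-av}, since
\(\int_{r\le R}r^{p-2}\dd y\le CR^{p+1}\).

The left-hand side of \eqref{eq:mean} is a multiple of the identity.  Its trace
is \(\beta\int h\cdot\nabla\Phi\dd m\), by integration by parts.  There is no
boundary term, since \(\rho\) vanishes to infinite order at the origin.
Unfolding the integral gives \eqref{eq:mean}.  Finally,
\[
 |\zeta_N[H]|\le\frac C\ell\int_{r\le R}r^{-3}e^{-\beta\eps/r}\dd y\le C.
 \qedhere
\]
\end{proof}

The next lemma identifies the leading order of quadratic expressions.  It also
shows that different periodic images of the tracer decouple.

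\begin{lemma}\label{lem:log}
Let \(F_\eps(y,u)\) and \(F_\eps'(y,u)\) be scalar functions bounded by
\(C(1+u)\one_{r\le R}\), for a fixed \(R\).  Suppose that they converge almost
everywhere to \(F\) and \(F'\).  Then
\[
 \frac1{\eps^2\ell}\int\Pi(F_\eps k)\cdot\Pi(F_\eps'k)\dd m
 \longrightarrow
 8\pi\int_{\R^3}\int_0^\infty FF'\mu(u)\dd u\,\frac{\mathrm dy}{r^2}.
\]
The same limit holds with \(|k|\) in place of \(k\).
\end{lemma}

\begin{proof}
The integral is the finite sum over \(\nu\in\Z^3\) of
\[
 I_\nu=\int_{\R^6}(F_\eps k)(y,v)\cdot(F_\eps'k)(y+\nu,v)\,\rho\mu\dd y\dd v.
\]
The term \(I_0\) gives the stated limit, by \eqref{eq:cloud},
\eqref{eq:k-av}, \eqref{eq:dominate}, and dominated convergence.

Let \(\nu\ne0\) and \(\eta>0\).  Split \(k=k'+k''\), where
\(k'=k\one_{|v/u+n|<\eta}\).  Since
\[
 |a|^2=(w-u)^2+uw\,|v/u+n|^2,
\]
we have \(|k''|\le2\eps/(ru\eta)\).  By the Cauchy--Schwarz inequality, the
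terms containing \(k''\) are \(O_\eta(\eps^2\sqrt\ell)\).  The product
\(|k'(y,v)||k'(y+\nu,v)|\) vanishes unless \(y\) belongs to
\[
 D_\eta:=\{y:|n(y)-n(y+\nu)|<2\eta\}.
\]
By \eqref{eq:dominate},
\[
 \limsup_{N\to\infty}\frac{|I_\nu|}{\eps^2\ell}
 \le C\Bigl(\int_{D_\eta\cap\{r\le R\}}r^{-2}\dd y\Bigr)^{1/2}.
\]
As \(\eta\downarrow0\), the sets \(D_\eta\) decrease to a subset of a line.
Hence the right-hand side tends to zero.  The same proof applies to \(|k|\).
\end{proof}

\subsection{The time-dependent corrector}

A \emph{cutoff} is a symmetric function \(\chi\in C_c^\infty(\R^3;[0,1])\) that
equals one near the origin and vanishes near every other lattice point.  Set
\[
 \omega(\chi)^2:=\int_{\R^3}|\nabla\chi|^2r^{-2}e^{-r}\dd y.
\]
Fix a radial function \(\varphi\in C_c^\infty(\{r<1\};[0,1])\) that equals one
for \(r\le1/2\).  For \(R\ge1\) and \(0<b\le1/4\), the cutoff
\[
 \chi(y)=\varphi(y/R)\prod_{\nu\ne0}\bigl(1-\varphi((y-\nu)/b)\bigr)
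\]
satisfies \(\omega(\chi)^2\le C(e^{-R/2}+b)\).  There is therefore a sequence
of cutoffs such that
\begin{equation}\label{eq:chi}
 \chi\to1\ \text{almost everywhere},\qquad \omega(\chi)\to0.
\end{equation}

For a cutoff \(\chi\), a function \(\theta\in C_c^\infty((-1,T+1))\), and
\(s\in[0,T]\), define
\begin{equation}\label{eq:corrector}
 H_s^\theta:=\chi(y)\,\theta(s+r/w)\,k,\qquad h_s^\theta:=\Pi H_s^\theta.
\end{equation}
For an incoming particle, \(s+r/w\) approximates the time of its collision with
the tracer.

\begin{proposition}\label{prop:corrector}
The fields \(H_s^\theta\) are admissible with
\(\Omega=\operatorname{supp}\chi\), uniformly in \(s\) and \(N\).  They have
the following properties.
\begin{enumerate}
\item[(i)] The remainder
\(\cR_s:=\Pi(\partial_s+\cA_0)H_s^\theta-\theta(s)\eps\nabla g\) is
equivariant, and
\[
 \limsup_{N\to\infty}\,\sup_{0\le s\le T}\frac{\norm{\cR_s}_2}{\eps\sqrt\ell}
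 \le C_T\norm\theta_{L^\infty}\,\omega(\chi),
\]
where \(C_T\) depends only on \(\beta\) and \(T\).
\item[(ii)] We have
\(\sup_{0\le s\le T}|\zeta_N[H_s^\theta]-\zeta\theta(s)|\le C/\ell\).
\item[(iii)] For two functions \(\theta_1,\theta_2\), the matrix
\((\eps^2\ell)^{-1}\int h_s^{\theta_1}\otimes h_s^{\theta_2}\dd m\) converges to
\(c_{\chi,s}(\theta_1,\theta_2)\,\Id\), where
\[
 c_{\chi,s}(\theta_1,\theta_2):=\frac{8\pi}3\int_{\R^3}\int_0^\infty
 \chi^2\,(\theta_1\theta_2)(s+r/u)\,\mu(u)\dd u\,\frac{\mathrm dy}{r^2}.
\]
If \(\chi\) is replaced by \(1\), this expression equals
\((2\zeta/\beta)\int_s^\infty\theta_1\theta_2\).
\end{enumerate}
\end{proposition}

\begin{proof}
Wherever \(\theta(s+r/w)\) or \(\theta'(s+r/w)\) is nonzero, we have
\(r\le(T+1)w\).  There,
\[
 |\nabla_v(r/w)|+|\nabla_y(r/w)|\le C/w,\qquad |k|/w\le4q\le Cqw/r.
\]
Also \(|\nabla\chi||k|\le Cqw/r\).  With \eqref{eq:k-point}, this proves
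admissibility.

For part~(i), Lemma~\ref{lem:kepler} gives
\[
 (\partial_s+\cA_0)H_s^\theta
 =-\chi\theta\,\frac{\eps n}{r^2}
 +\chi\theta'\Bigl(1+\frac{n\cdot v}w\Bigr)k+(v\cdot\nabla\chi)\,\theta k,
\]
where \(\theta\) and \(\theta'\) are evaluated at \(s+r/w\).  Replacing
\(\theta\) by \(\theta(s)\) in the first term costs at most
\(C\chi\eps/(rw)\).  The second term obeys the same bound by
\eqref{eq:k-radial}.  Moreover, \(\nabla g+\Pi(\chi n/r^2)\) is bounded.  Since
\(\norm{\Pi(\chi/(ru))}_2\le C\), we obtain
\[
 \norm{\cR_s}_2\le C\eps+\norm\theta_{L^\infty}
 \bigl\lVert\Pi\bigl(u|\nabla\chi|\one_{r\le(T+1)w}|k|\bigr)\bigr\rVert_2.
\]
By Lemma~\ref{lem:log}, the square of the last norm, divided by
\(\eps^2\ell\), tends to
\[
 8\pi\int_{\R^3}\frac{|\nabla\chi|^2}{r^2}
 \int_{r/(T+1)}^\infty u^2\mu(u)\dd u\dd y\le C_T^2\,\omega(\chi)^2.
\]

For part~(ii), the term containing \(\sF\) in \eqref{eq:zetaN} is
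\(O(1/\ell)\), by \eqref{eq:k-av} and \eqref{eq:F}.  Using
\eqref{eq:k-radial}, we get
\[
 \zeta_N[H_s^\theta]=\frac\beta{3\ell}\int_{\R^6}
 \chi\,\theta(s+r/w)\,\frac{1+2\av q}{r^3w}\,\rho\mu\dd y\dd v+O(1/\ell).
\]
Choose \(r_0\le1/2\) such that \(\chi=1\) for \(r\le r_0\).  Since
\(\av q\le1/2\) and \(\rho\le Ce^{-\beta\eps/r}\), the regions \(r\le\eps\) and
\(r\ge r_0\) contribute \(O(1)\) to the integral.  For \(\eps\le r\le r_0\),
\begin{gather*}
 |\theta(s+r/w)-\theta(s)|\le\frac{Cr}u,\qquad |\rho-1|\le\frac{C\eps}r,\\
 \av q\le\frac Cu\Bigl(\frac\eps r\Bigr)^{1/2},\qquad
 0\le\frac1u-\frac1w\le\frac1{u^2}\Bigl(\frac{2\eps}r\Bigr)^{1/2}.
\end{gather*}
The bound on \(\av q\) follows from \eqref{eq:q-av} with \(p=4/3\) and
H\"older's inequality.  Each of these four errors contributes \(O(1)\).  The
integral therefore equals
\[
 \theta(s)\int_{\eps\le r\le r_0}\frac{\mathrm dy}{r^3}\int\frac\mu u\dd v+O(1)
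 =4\pi\ell\sqrt{2\beta/\pi}\;\theta(s)+O(1).
\]
Since \(\frac{4\pi\beta}3\sqrt{2\beta/\pi}=\zeta\), part~(ii) follows.

The matrix in part~(iii) is a multiple of the identity, and
Lemma~\ref{lem:log} gives the limit of its trace.  When \(\chi=1\), the
substitution \(r=ut\) produces the factor
\(\frac{32\pi^2}3\int_0^\infty u\mu(u)\dd u=2\zeta/\beta\).
\end{proof}

\section{Derivation of the Langevin equation}\label{sec:langevin}

In this section we assume that
\begin{equation}\label{eq:mass}
 \eps^{-2}\le M\le CM_*.
\end{equation}
This holds for large \(N\) in both main theorems, because
\(M_*\eps^2\ge N^{4\kappa}\).  Define
\[
 B_N(t):=\frac M{\sqrt{M_*}}\bigl(V(t)-V(0)\bigr)+\zeta Y_N(t).
\]
This is the momentum received by the tracer after the predicted friction has
been removed, divided by \(\sqrt{M_*}\).  We show that it converges to a
Brownian motion.

\subsection{The momentum balance}

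\begin{lemma}\label{lem:balance}
Let \(H_s\) be admissible with radius \(R\), uniformly in \(s\), and smooth in
\(s\).  Along the flow \eqref{eq:newton},
\begin{equation}\label{eq:balance}
 \frac{\mathrm d}{\mathrm ds}S_s(h_s)
 =S_s\bigl(\Pi(\partial_s+\cA_0)H_s\bigr)+M_*\zeta_N[H_s]\,V+\cE_s,
\end{equation}
where
\begin{equation}\label{eq:error}
 \E|\cE_s|\le C\eps\sqrt{NR}=C\sqrt{M_*R/\ell}.
\end{equation}
\end{lemma}

\begin{proof}
We have \(\dot y_j=v_j-V\) and \(\dot v_j=-\nabla\Phi(y_j)+E_j\).  The chain
rule and \eqref{eq:mean} give \eqref{eq:balance} with
\[
 \cE_s=S_s\bigl(\Pi(\sF\cdot\nabla_vH_s)\bigr)
 -V\cdot S_s\Bigl(\nabla_yh_s-\int\nabla_yh_s\dd m\Bigr)+\cC(h_s).
\]
All terms are evaluated at the configuration at time \(s\), whose law is
\(\sG_N\).

The function in the first term is equivariant, so \eqref{eq:linear} and
\eqref{eq:n2} bound this term in \(L^1\) by \(C\eps\sqrt{NR}\).  By
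\eqref{eq:n3}, the second term has \(L^2(\sQ_N)\) norm at most
\(C\sqrt{NR/M}\), which is at most \(C\eps\sqrt{NR}\) by \eqref{eq:mass}.  Its
\(L^1(\sG_N)\) norm is then controlled by \eqref{eq:transfer}.

For the third term, take \(p=3/(2+\kappa)\) in Lemma~\ref{lem:commutator}.  By
\eqref{eq:n2} and \eqref{eq:n3},
\[
 \E|\cC(h_s)|\le C\eps\sqrt{NR}+C(N\eps)^{(1+2\kappa)/3}\sqrt R.
\]
Assumption~\ref{ass} gives
\[
 (N\eps)^{(1+2\kappa)/3}\le N^{2\kappa/3}(N\eps^4)^{-1/6}\,\eps\sqrt N
 \le\eps\sqrt N.\qedhere
\]
\end{proof}

\subsection{The noise}

\begin{lemma}\label{lem:CLT}
Fix a cutoff \(\chi\) and functions \(\theta_1,\ldots,\theta_J\) as in
\eqref{eq:corrector}.  Under \(\sG_N\), the vectors
\(M_*^{-1/2}S(h_0^{\theta_i})\), \(1\le i\le J\), converge jointly in law to
centered Gaussian vectors with covariances
\(c_{\chi,0}(\theta_i,\theta_j)\,\Id\).
\end{lemma}

\begin{proof}
Let \(f\) be a fixed linear combination of the components of the fields
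\(M_*^{-1/2}h_0^{\theta_i}\).  By Proposition~\ref{prop:corrector}(iii),
\(N\norm f_2^2\) converges to the corresponding variance \(\sigma^2\).  By
\eqref{eq:n1}, we have \(N\norm f_4^4\le C/M_*\to0\).

Let \(\bar f(y):=\int f\mu\dd v\) and \(\tilde f:=f-\bar f\).  The function
\(\bar f\) has mean zero, and \(N\norm{\bar f}_2^2\le C/\ell\) by
\eqref{eq:n2}.  Hence \(S(\bar f)\to0\) in \(L^1(\sG_N)\).

Set \(s_p(y):=\int|\tilde f|^p\mu\dd v\).  Under \(\sQ_N\), the mean of
\(S(s_2)\) tends to \(\sigma^2\).  Its variance and the mean of \(S(s_4)\) are
both at most \(N\norm{\tilde f}_4^4\to0\).  By \eqref{eq:transfer},
\[
 S(s_2)\to\sigma^2,\qquad S(s_4)\to0\qquad\text{in \(\sG_N\)-probability}.
\]
Conditionally on the positions, the velocities under \(\sG_N\) are independent
with density \(\mu\).  Thus \(S(\tilde f)\) is conditionally a sum of
independent centered variables.  By Lyapunov's theorem, its conditional
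characteristic function converges in probability to that of
\(\mathcal N(0,\sigma^2)\).  We conclude by taking expectations and using the
Cram\'er--Wold device.
\end{proof}

\subsection{Convergence of the momentum transfer}

\begin{proposition}\label{prop:langevin}
Assume \eqref{eq:mass}.  Under \(\sG_N\), the finite-dimensional distributions
of \((P_N(0),B_N)\) converge to those of \((P(0),\sqrt{2\zeta/\beta}\,W)\),
where \(P(0)\) has density \(\mu\) and is independent of \(W\).
\end{proposition}

\begin{proof}
Fix a cutoff \(\chi\) and a function \(\theta\) as in \eqref{eq:corrector},
with \(0\le\theta\le1\) and \(\theta=1\) on \([0,t]\).  Set
\[
 \Delta_N(s):=\zeta_N[H_s^\theta]-\zeta\theta(s).
\]
Since \(\partial_sH_s^\theta=H_s^{\theta'}\), we may apply
Proposition~\ref{prop:corrector}(ii) to both \(\theta\) and \(\theta'\).  This
gives \(|\Delta_N|+|\Delta_N'|\le C/\ell\).

Insert \(H_s^\theta\) into \eqref{eq:balance}, use
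\(S(\eps\nabla g)=M\dot V\), and integrate over \([0,t]\).  We obtain
\begin{equation}\label{eq:main}
 \begin{aligned}
 B_N(t)+\frac{S_0(h_0^\theta)}{\sqrt{M_*}}
 ={}&\frac{S_t(h_t^\theta)}{\sqrt{M_*}}
 -\int_0^t\frac{S_s(\cR_s)+\cE_s}{\sqrt{M_*}}\dd s\\
 &-\Delta_N(t)Y_N(t)+\int_0^t\Delta_N'(s)Y_N(s)\dd s.
 \end{aligned}
\end{equation}

We first bound \(D_N:=\sup_{t\le T}\E|Y_N(t)|\), which is finite for each
\(N\).  Take \(\theta=1\) on \([0,T]\).  By stationarity and \eqref{eq:mass},
\(M\,\E|V(t)-V(0)|\le C\sqrt{M_*}\).  Using \eqref{eq:linear},
\eqref{eq:n1}, \eqref{eq:error}, and Proposition~\ref{prop:corrector}(i) in
\eqref{eq:main}, we get
\[
 \zeta D_N\le C+CD_N/\ell.
\]
Hence \(D_N\le C\) for large \(N\).  For every fixed \(\theta\) and \(\chi\),
the second line of \eqref{eq:main} therefore tends to zero in \(L^1\).

Now fix \(t_1,\ldots,t_J\in[0,T]\) and \(0<\eta<1\).  Choose
\(\theta_i\in C_c^\infty((-1,t_i+\eta);[0,1])\) equal to one on \([0,t_i]\).
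By Proposition~\ref{prop:corrector}(iii),
\[
 \lim_{N\to\infty}\frac{\norm{h_{t_i}^{\theta_i}}_2^2}{\eps^2\ell}
 \le\frac{6\zeta}\beta\int_{t_i}^\infty\theta_i^2\le\frac{6\zeta\eta}\beta.
\]
Combining this with \eqref{eq:linear}, \eqref{eq:error}, and
Proposition~\ref{prop:corrector}(i), we deduce from \eqref{eq:main} that
\begin{equation}\label{eq:approx}
 \limsup_{N\to\infty}\E\Bigl|B_N(t_i)
 +\frac{S_0(h_0^{\theta_i})}{\sqrt{M_*}}\Bigr|
 \le C_T'\bigl(\sqrt\eta+\omega(\chi)\bigr).
\end{equation}
The constant \(C_T'\) depends only on \(\beta\) and \(T\).

The variables \(S_0(h_0^{\theta_i})\) are independent of \(P_N(0)\), and
Lemma~\ref{lem:CLT} identifies their limit.  Let \(\chi\) run through the
sequence \eqref{eq:chi}, and then let \(\eta\downarrow0\).  The right-hand side
of \eqref{eq:approx} tends to zero.  By dominated convergence,
\[
 c_{\chi,0}(\theta_i,\theta_j)\longrightarrow
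 \frac{2\zeta}\beta\int_0^\infty\theta_i\theta_j\longrightarrow
 \frac{2\zeta}\beta\min\{t_i,t_j\}.
\]
Testing against bounded Lipschitz functions proves the proposition.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:BM}]
By stationarity, \(\E|B_N(t)-\zeta Y_N(t)|\le C\sqrt{M/M_*}\to0\).  The result
follows from Proposition~\ref{prop:langevin}.
\end{proof}

\section{Tightness and the Ornstein--Uhlenbeck limit}\label{sec:tight}

In this section, \(M_*/M\to\lambda\in(0,\infty)\).  To control increments over
a time \(\delta\), we use a corrector supported within distance \(\delta\) of
the tracer.

\begin{lemma}\label{lem:tight}
For every dyadic number \(\delta\in[\eps,1/4]\),
\[
 \E\sup_{\substack{s,t\in[0,T]\\|t-s|\le\delta}}|P_N(t)-P_N(s)|
 \le C\delta^{1/6}.
\]
\end{lemma}

\begin{proof}
Let \(H:=\varphi(y/\delta)k\).  By \eqref{eq:k-point}, this field is admissible
with radius \(\delta\) and \(\Omega=\{r\le1/4\}\), uniformly in \(\delta\).
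Lemma~\ref{lem:kepler} gives \(\Pi\cA_0H=\eps\nabla g+\mathcal G\), where
\(\mathcal G\) is equivariant and
\[
 |\mathcal G|\le C\delta^{-1}uk_\delta+C\eps(d+\delta)^{-2}.
\]
By \eqref{eq:n1} and \(\eps\le\delta\), both \(f=h\) and
\(f=\delta\mathcal G\) satisfy
\begin{equation}\label{eq:f}
 \norm f_2^2\le C\eps^2\ell\delta,\qquad \norm f_4^4\le C\eps^2\delta.
\end{equation}
Since \(M_*\delta\ge N\eps^3\ge1\), inequality \eqref{eq:linear} yields
\begin{equation}\label{eq:L3}
 \norm{S(f)}_{L^3(\sG_N)}\le C\sqrt{M_*\delta}.
\end{equation}

The balance \eqref{eq:balance} now reads
\[
 M\dot V=\frac{\mathrm d}{\mathrm ds}S_s(h)-S_s(\mathcal G)
 -M_*\zeta_N[H]V-\cE_s.
\]
We integrate it over \([t,t+\delta]\) and use \eqref{eq:L3}, stationarity, and
\(|\zeta_N[H]|\le C\).  This gives
\[
 |P_N(t+\delta)-P_N(t)|\le I_t+M^{-1/2}\int_t^{t+\delta}|\cE_s|\dd s,
 \qquad \norm{I_t}_{L^3(\sG_N)}\le C\sqrt\delta.
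\]
The interval \([0,T+1]\) contains at most \(C/\delta\) points of
\(\delta\Z\).  Together with \eqref{eq:error}, this implies
\begin{equation}\label{eq:max}
 \E\max_{t\in\delta\Z\cap[0,T+1]}|P_N(t+\delta)-P_N(t)|
 \le C\delta^{-1/3}\sqrt\delta+C\sqrt\delta\le C\delta^{1/6}.
\end{equation}

It remains to control shorter times.  Let \(\delta_0\) be the dyadic number in
\([\eps,2\eps)\).  By \eqref{eq:cloud},
\(\norm{\eps\nabla g}_2^2\le C\eps\) and \(\norm{\eps\nabla g}_4^4\le C/\eps\).
Thus \(f=\delta_0\eps\nabla g\) satisfies \eqref{eq:f}, and hence
\eqref{eq:L3}, with \(\delta=\delta_0\).  It follows that
\begin{equation}\label{eq:osc}
 \E\max_{t\in\delta_0\Z\cap[0,T+1]}\int_t^{t+\delta_0}|\dot P_N|\dd s
 \le C\delta_0^{1/6}.
\end{equation}

Any interval of length at most \(\delta\) is a union of at most two dyadic
intervals of each length between \(\delta_0\) and \(\delta\), together with at
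most two subintervals of dyadic intervals of length \(\delta_0\).  Summing
\eqref{eq:max} over these lengths and adding \eqref{eq:osc} proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:OU}]
Suppose first that \(f_0=\mu\).  By Lemma~\ref{lem:tight}, the laws of \(P_N\)
are tight in \(C([0,T];\R^3)\).  We have
\[
 B_N(t)=\sqrt{M/M_*}\,\bigl(P_N(t)-P_N(0)\bigr)
 +\zeta\sqrt{M_*/M}\int_0^tP_N(s)\dd s.
\]
By Proposition~\ref{prop:langevin}, every limit point \(P\) satisfies
\[
 \lambda^{-1/2}\bigl(P(t)-P(0)\bigr)+\zeta\lambda^{1/2}\int_0^tP(s)\dd s
 =\sqrt{2\zeta/\beta}\,W(t)
\]
for a Brownian motion \(W\) independent of \(P(0)\).  This is \eqref{eq:OU},
whose solution is unique.  The covariances converge because \(P_N(t)\) has
density \(\mu\) for every \(t\) and \(N\).

For general \(f_0\), the initial law has density \((f_0/\mu)(P_N(0))\) with
respect to \(\sG_N\).  The law of the solution of \eqref{eq:OU} has the
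corresponding density with respect to the stationary process.  Approximating
\(f_0/\mu\) in \(L^1(\mu)\) by bounded continuous functions reduces the claim
to the first case.
\end{proof}

\begin{remark}\label{rem:iid}
The convergences in law in both theorems also hold with \(\sG_N\) replaced by
the product law \(\sQ_N\), which is not invariant.  Indeed, by
\eqref{eq:density} and Proposition~\ref{prop:partition}, the relative entropy
of \(\sQ_N\) with respect to \(\sG_N\) equals
\(\log\E_0e^{-\beta\cU(g)}\le C\).  The entropy inequality then gives
\[
 \sQ_N(A)\le\frac C{\log\bigl(1+1/\sG_N(A)\bigr)}
\]
for every event \(A\).  Hence tightness and all the approximations in
probability carry over to \(\sQ_N\).  The proof of Lemma~\ref{lem:CLT} applies
to \(\sQ_N\) without change.
\end{remark}

\begin{thebibliography}{99}

\bibitem{vBE}
B.~von Bahr and C.-G.~Esseen.
Inequalities for the \(r\)th absolute moment of a sum of random variables,
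\(1\le r\le2\).
\emph{Ann. Math. Statist.}, 36:299--303, 1965.

\bibitem{BHJ}
J.~Barr\'e, M.~Hauray, and P.-E.~Jabin.
Stability of trajectories for \(N\)-particle dynamics with a singular
potential.
\emph{J. Stat. Mech.}, P07005, 2010.

\bibitem{BGS1}
T.~Bodineau, I.~Gallagher, and L.~Saint-Raymond.
The Brownian motion as the limit of a deterministic system of hard-spheres.
\emph{Invent. Math.}, 203:493--553, 2016.

\bibitem{BGS2}
T.~Bodineau, I.~Gallagher, and L.~Saint-Raymond.
Derivation of an Ornstein--Uhlenbeck process for a massive particle in a
rarified gas of particles.
\emph{Ann. Henri Poincar\'e}, 19:1647--1709, 2018.

\bibitem{Chandrasekhar}
S.~Chandrasekhar.
Dynamical friction. I.
\emph{Astrophys. J.}, 97:255--262, 1943.

\bibitem{DGR}
M.~G.~Delgadino, R.~Gvalani, and M.~Rosenzweig.
Sharp mean-field estimates for diffusive log/Riesz gases in the
Hilbert--Schmidt regime.
arXiv:2609.02743, 2026.

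\bibitem{DJ2d}
M.~Duerinckx and P.-E.~Jabin.
A duality method for mean-field limits with singular interactions: the 2D
Vlasov--Poisson equation and fluctuations.
arXiv:2608.04104, 2026.

\bibitem{DJeq}
M.~Duerinckx and P.-E.~Jabin.
Preprint on singular mean-field limits for fluctuations around equilibrium,
2026.

\bibitem{DSR}
M.~Duerinckx and L.~Saint-Raymond.
Lenard--Balescu correction to mean-field theory.
\emph{Probab. Math. Phys.}, 2:27--69, 2021.

\bibitem{DGL}
D.~D\"urr, S.~Goldstein, and J.~L.~Lebowitz.
A mechanical model of Brownian motion.
\emph{Comm. Math. Phys.}, 78:507--530, 1981.

\bibitem{FengWang}
X.~Feng and Z.~Wang.
Modulated Gibbs measure and mean-field limit for 3D
Vlasov--Poisson--Fokker--Planck equations.
arXiv:2609.08640, 2026.

\bibitem{FKM}
G.~W.~Ford, M.~Kac, and P.~Mazur.
Statistical mechanics of assemblies of coupled oscillators.
\emph{J. Math. Phys.}, 6:504--515, 1965.

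\bibitem{HoferWinter}
R.~M.~H\"ofer and R.~Winter.
A fast point charge interacting with the screened Vlasov--Poisson system.
\emph{Arch. Ration. Mech. Anal.}, 248, 2024.

\bibitem{Holley}
R.~Holley.
The motion of a heavy particle in an infinite one dimensional gas of hard
spheres.
\emph{Z. Wahrsch. Verw. Gebiete}, 17:181--219, 1971.

\bibitem{KusuokaLiang}
S.~Kusuoka and S.~Liang.
A classical mechanical model of Brownian motion with plural particles.
\emph{Rev. Math. Phys.}, 22:733--838, 2010.

\bibitem{Landau}
L.~D.~Landau.
Die kinetische Gleichung f\"ur den Fall Coulombscher Wechselwirkung.
\emph{Phys. Z. Sowjetunion}, 10:154--164, 1936.

\bibitem{NamNguyen}
P.~T.~Nam and T.~T.~Nguyen.
Propagation of chaos with singular potentials: a weighted duality approach.
arXiv:2611.25687, 2026.

\bibitem{NSV}
A.~Nota, S.~Simonella, and J.~J.~L.~Vel\'azquez.
On the theory of Lorentz gases with long range interactions.
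\emph{Rev. Math. Phys.}, 30:1850007, 2018.

\bibitem{PSV}
G.~C.~Papanicolaou, D.~Stroock, and S.~R.~S.~Varadhan.
Martingale approach to some limit theorems.
In \emph{Papers from the Duke Turbulence Conference}. Duke University, 1977.

\bibitem{PWY}
B.~Pausader, K.~Widmayer, and J.~Yang.
Stability of a point charge for the repulsive Vlasov--Poisson system.
Preprint, 2022.

\bibitem{Spitzer}
L.~Spitzer.
\emph{Physics of Fully Ionized Gases}.
Interscience, second edition, 1962.

\bibitem{WZ}
Z.~Wang and X.~Zhao.
Uniform partition-function estimates for Coulomb modulated energy at all
positive temperatures.
arXiv:2609.00867, 2026.

\end{thebibliography}

\end{document}
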